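\documentclass{llncs}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{amsmath,amssymb,amsfonts}
\begin{document}

\title{A $2$-approximation for $k$-connected subgraphs for every fixed $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\def\kcs {{\sc $k$-Connected Subgraph}}
\def\A {\mathbb{A}}
\def\B {\mathbb{B}}
\def\FF {{\cal F}}
\def\PP {{\cal P}}
\def\p {\partial}
\def\sem {\setminus}
\def\subs {\subseteq}
\def\opt {{\sf opt}}

\begin{abstract}
We show that the undirected {\kcs} problem admits approximation ratio $2$ for every fixed $k$.
This answers a question of Khuller and Raghavachari when $k$ is fixed.
Ratio $2$ was known for $k \leq 3$, while for an arbitrary fixed $k$ the best ratio was $4+\epsilon$, due to Nutov \cite{N}.
When $k$ is part of the input, we obtain ratio $2+\epsilon$ relative to the standard LP-relaxation,
provided that $n/\log^2 n=\Omega(k^{12}/\epsilon^2)$.
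The constant $2$ is best possible for this relaxation.
\end{abstract}

\section{Introduction}

A graph with more than $k$ nodes is {\bf $k$-connected} if it stays connected after any $k-1$ or fewer nodes are deleted.
We study the following problem in simple undirected graphs, where $n=|V|$.

\begin{center} \fbox{\begin{minipage}{0.96\textwidth} \noindent
\underline{\kcs} \\
{\em Input:} \ An integer $k$ and a $k$-connected graph $\hat G=(V,\hat E)$ with costs $c_e \geq 0$. \\
{\em Output:} A $k$-connected spanning subgraph of $\hat G$ whose cost is minimum.
\end{minipage}}\end{center}

Khuller and Raghavachari \cite{KR} asked whether this problem admits ratio $2$ (see \cite{BN} for the history).
The answer is known to be positive for $k \leq 3$ \cite{ADNP}.
Ratio $3$ is known for $k=4,5$ \cite{DN}, and ratio $4$ for $k=6,7$ \cite{KN}.
Cheriyan and V\'egh \cite{CV} obtained ratio $6$ when $n$ is large in terms of $k$, and $n \geq k^3$ suffices for this \cite{FNR}.
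Nutov \cite{N} obtained ratio $4+2/\ell$ for $n \geq 2^{\ell-1}k^{2\ell+1}$, hence $4+\epsilon$ for every fixed $k$.
Very recently Belgi and Nutov \cite{BN} gave the first constant ratio, $23$, that holds for all $n$ and $k$.
Table~1 compares these bounds with ours.

\begin{table}[htbp] \small
\begin{center}
\begin{tabular}{|l|l|l|} \hline
{\em Range} & {\em Previous ratio} & {\em This paper} \\ \hline \hline
$k=4,5$ & $3$ \cite{DN} & $2$ \\ \hline
$k=6,7$ & $4$ \cite{KN} & $2$ \\ \hline
any fixed $k$ & $4+\epsilon$ \cite{N} & $2$ \\ \hline
$k \leq n^{1/13}$ & $4+O(1/\log_k n)$ \cite{N} & $2+o(1)$ \\ \hline
all $n$ and $k$ & $23$ \cite{BN} & \\ \hline
\end{tabular}
\end{center}
\caption{Approximation ratios for undirected {\kcs}.}
\vspace*{-0.5cm}
\end{table}

Our main result settles the question of \cite{KR} for each fixed $k$.

\begin{theorem} \label{t:two}
For every fixed $k$, {\kcs} admits a deterministic polynomial time algorithm with approximation ratio $2$.
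\end{theorem}

Going below $2$ for some $k \geq 2$ would do the same for $k=2$, as one can add $k-2$ nodes joined to all other nodes at cost $0$.
To our knowledge this is open even for $2$-edge-connectivity, see \cite{HK}.

The exponent in the running time of Theorem~\ref{t:two} grows quickly with $k$.
The next theorem avoids this dependence.
Here $\tau$ is the optimal value of the standard Biset-LP relaxation, defined in Section~\ref{s:tools}.

\begin{theorem} \label{t:eps}
There are an absolute constant $C$ and a deterministic polynomial time algorithm that,
given an instance of {\kcs} and $0<\epsilon \leq 1$ with $n/\log^2 n \geq Ck^{12}/\epsilon^2$,
computes a solution of cost at most $(2+\epsilon)\tau$.
\end{theorem}

The integrality gap of the Biset-LP is at least $2-2/(n-k+1)$, see Section~\ref{s:eps}.
So for $k \leq n^{1/13}$ the gap tends to exactly $2$.
As a by-product we also lower the threshold for ratio $4+2/\ell$ to $n \geq k[(4k-3)^\ell+1]$; see the remark after Lemma~\ref{l:union}.

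We do not obtain ratio $2$ for all $n$ and $k$ in time polynomial in both, and this remains open.
By \cite{LN} it would imply ratio $2$ for directed graphs, where the best known ratio is $12$ \cite{BN}.

The algorithms of \cite{CV,N} pay at least twice for a subproblem that has ratio $2$. We pay only once.
For a root $r$, a subgraph with no cut of fewer than $k$ nodes that avoids $r$ can be found at cost $2\tau$.
For $k \leq 3$ the cuts through $r$ are handled in \cite{ADNP} by making $r$ a node of degree $k$.
For general $k$ we show that one of two small structures always exists, and that either one takes care of these cuts.
\begin{itemize}
\item
The first is a small region with a much smaller boundary.
The cut covering lemma of Kratsch and Wahlstr\"om \cite{KW} gives a root in the region such that every cut can be moved off it.
\item
The second is a small edge set that pairwise $k$-connects some $k$ nodes. These nodes then serve together as the root.
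\end{itemize}
The dichotomy resembles the ``recursive understanding'' technique of parameterized algorithms, c.f. \cite{CCHPP}.
We prove it with sublinear expanders, in the spirit of Koml\'os and Szemer\'edi \cite{KS} and Shapira and Sudakov \cite{SS}.
For Theorem~\ref{t:two} the edge set must have $O(\log n)$ edges.
For this we use an idea of Montgomery \cite{Mo}: expand only to size $n^{1-\eta}$, and then apply the pigeonhole principle.

\section{Bisets, roots and anchors} \label{s:tools}

We assume $k \geq 2$, and write $\opt$ for the optimal solution cost.
For a node set $Y$ of a graph $G$, let $N_G(Y)$ be the set of nodes outside $Y$ that have a neighbor in $Y$.
A {\bf separation} of $G$ is a partition $(Y,X,Y')$ of its nodes such that the {\bf sides} $Y,Y'$ are nonempty and no edge joins them.

\begin{definition}
A {\bf biset} is a pair $\A=(A,A^+)$ of node sets with $A \subs A^+$.
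It has {\bf inner part} $A$, {\bf outer part} $A^+$, {\bf boundary} $\p\A=A^+ \sem A$ and {\bf co-set} $A^*=V \sem A^+$.
It is {\bf void} if $A=\emptyset$, and {\bf proper} if both $A$ and $A^*$ are nonempty.
An edge {\bf covers} $\A$ if it joins $A$ to $A^*$, and $\delta(\A)$ is the set of such edges.
Let $\A \sem \B=(A \sem B^+,A^+ \sem B)$.
\end{definition}

An edge that covers $\A \sem \B$ covers $\A$ or $\B$. We also have
\begin{equation} \label{e:posi}
|\p(\A \sem \B)|+|\p(\B \sem \A)|=|\p\A|+|\p\B| \ .
\end{equation}
The Biset-LP of Frank and Jord\'an \cite{FJ} is
$$
\tau=\min\{c \cdot x \ : \ x(\delta(\A)) \geq k-|\p\A| \mbox{ for all proper } \A, \ \ 0 \leq x \leq 1\} \ .
$$
It can be solved in polynomial time, and $\tau \leq \opt$. The support of any feasible $x$ is $k$-connected.

A graph $J$ is {\bf $k$-in-connected to $r$} if it has $k$ internally disjoint paths from each other node to $r$.
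In this case $J-X$ is connected whenever $|X|<k$ and $r \notin X$.
The next lemma follows by bidirecting the edges, as in \cite{KR}, from the integrality theorem for directed rooted connectivity.

\begin{lemma}[\cite{FT,F}] \label{l:root}
Let $0 \leq x \leq 1$ satisfy $x(\delta(\A)) \geq k-|\p\A|$ for all non-void $\A$ with $r \in A^*$.
Then a spanning subgraph that is $k$-in-connected to $r$ and has cost at most $2c \cdot x$ can be computed in polynomial time.
\end{lemma}

We now describe two situations in which one rooted problem suffices.

\begin{definition}
An edge set $F$ is an {\bf anchor} for a set $R$ of $k$ nodes if,
for every $X$ with $|X|<k$, all nodes of $R \sem X$ lie in one component of $(V,F)-X$.
Equivalently, any two nodes of $R$ are joined in $F$ by an edge or by $k$ internally disjoint paths.
\end{definition}

\begin{lemma} \label{l:anchor}
Given an anchor $F$ for $R$, a $k$-connected spanning subgraph of cost at most $c(F)+2\tau$ can be computed in polynomial time.
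\end{lemma}
\begin{proof}
Join a new node $r$ to the nodes of $R$ by edges of cost $0$, and extend an optimal LP solution by the value $1$ on these edges.
The condition of Lemma~\ref{l:root} holds. It is inherited if $A^+ \neq V$, and if $A^+=V$ then $|A \cap R|+|\p\A| \geq k$.
Let $J$ be the resulting subgraph with $r$ removed.
If $|X|<k$, then every node of $J-X$ has a path to $R \sem X$. Hence $(J \cup F)-X$ is connected.
\qed
\end{proof}

For node sets $S,T$ of a digraph, an {\bf $(S,T)$-cut} is a node set that meets every path from $S$ to $T$.
It may meet $S$ and $T$, and it must contain $S \cap T$.

\begin{lemma}[{\cite[Theorem 3]{KW}}] \label{l:KW}
Let $S,T$ be node sets of a digraph and let $\rho$ be the minimum size of an $(S,T)$-cut.
There is a set $Z$ of $O(|S| \cdot |T| \cdot \rho)$ nodes that contains a minimum $(S',T')$-cut for all $S' \subs S$ and $T' \subs T$.
\end{lemma}

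Only the existence of $Z$ is needed, so our algorithms are deterministic.
From now on let $q=\alpha k^4$, where $\alpha \geq 12$ is a sufficiently large absolute integer constant.

\begin{lemma} \label{l:irrelevant}
Let $G$ be $k$-connected. Let $\A$ be a biset covered by no edge of $G$, with $|\p\A| \leq 12k$, $|A^+| \geq q$ and $|A^*| \geq k$.
Let $F$ be the set of edges of $G$ that have an end in $A$.
Then there is $r \in A$ such that $J \cup F$ is $k$-connected for every spanning subgraph $J$ of $G$ that is $k$-in-connected to $r$.
\end{lemma}
\begin{proof}
Let $T=\p\A$ and $D=(A^+,F)$. Bidirect $D$, and for each $z \in T$ add $k$ {\bf copies} of $z$.
A copy has an arc to every neighbor of $z$ in $D$, and no entering arcs.
Let $S$ consist of $T$ and all the copies.
Lemma~\ref{l:KW} gives a set $Z$ of size $O(k|T|^3)=O(k^4)$. By the choice of $q$ there is a node $r \in A \sem Z$.

Let $J$ be $k$-in-connected to $r$, and suppose that $J \cup F$ has a separation $(B,X,C)$ with $|X|<k$.
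Since $|A^*| \geq k$, we may assume that $C \cap A^* \neq \emptyset$.
Also $B \not\subs A$, since otherwise all edges of $G$ at $B$ are in $F$ and $X$ separates $G$.

Let $T_B,T_X,T_C$ be the intersections of $T$ with $B,X,C$.
Let $S'$ consist of $T_X$ and the copies of the nodes in $T_B$, and let $T'=T_X \cup T_C$.
Then $X \cap A^+$ is an $(S',T')$-cut.
So there is a minimum $(S',T')$-cut $X' \subs Z$ with $|X'| \leq |X \cap A^+|<k$, and $T_X \subs X'$.

Every $z \in T_B$ has a copy $z' \notin X'$.
A path to $T'$ that passes through $z$, or starts at a copy of $z$, can be restarted from $z'$.
By minimality, $X'$ therefore contains no copies and no nodes of $T_B$.
For the same reason $D-X'$ has no path from $T_B$ to $T_C$.

Let $B'$ consist of $B \cap A^*$ and the nodes reachable from $T_B$ in $D-X'$. Let $X''=X' \cup (X \cap A^*)$.
Then $|X''|<k$ and $r \notin X''$. Moreover,
$$
B' \cap X''=\emptyset \ , \qquad B' \sem A=B \sem A \neq \emptyset \ , \qquad X \sem A \subs X'' \ .
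$$
Consider an edge $uv$ of $J$ with $u \in B'$.
If it has an end in $A$, then it is an edge of $D$, so $v \in B' \cup X'$.
Otherwise $u \in B \sem A$, so $v \in (B \cup X) \sem A \subs B' \cup X''$.
Thus $X''$ separates $B'$ from $C \cap A^*$ in $J$. This contradicts the assumption that $J$ is $k$-in-connected to $r$.
\qed
\end{proof}

We need two more tools. As in \cite{N}, a biset family $\FF$ is {\bf weakly posi-uncrossable}
if it contains $\A \sem \B$ or $\B \sem \A$ whenever $\A,\B \in \FF$ and both differences are non-void.
The next lemma sharpens bounds from \cite{CV,FNR,N}, and its proof refines their coloring argument.
The earlier bounds involve the product of the inner size and the boundary size, and ours involves their sum.

\begin{lemma} \label{l:union}
Let $\FF$ be a weakly posi-uncrossable family with $|A^+| \leq p$ for all $\A \in \FF$.
Suppose that at most $\nu$ non-void members of $\FF$ have pairwise disjoint inner parts.
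Then the union $U$ of the inner parts has at most $(2p-1)\nu$ nodes.
\end{lemma}
\begin{proof}
For each $u \in U$ choose $\A_u \in \FF$ with $u \in A_u$ and $|A_u|$ minimum.
Draw an arc from $u$ to every other node of $A_u^+ \cap U$.
All outdegrees are at most $p-1$, so the underlying graph is $(2p-2)$-degenerate and thus $(2p-1)$-colorable.

Let $u,v$ have the same color. Then $u \in A_u \sem A_v^+$ and $v \in A_v \sem A_u^+$.
So one of the two differences, say $\A_u \sem \A_v$, is in $\FF$.
By the choice of $\A_u$ we get $A_u \cap A_v^+=\emptyset$.
Hence each color class has at most $\nu$ nodes.
\qed
\end{proof}

\noindent{\em Remark.}
In each iteration of the algorithm of \cite{N} the root set grows by a factor of at most $2k^2-3k+2$.
This factor comes from bounding $|U|$ for a weakly posi-uncrossable family with $|A| \leq k$ and $|\p\A| \leq k-1$,
all of whose inner parts meet the root set.
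Lemma~\ref{l:union} with $p=2k-1$ replaces the factor by $4k-3$.
So that algorithm has ratio $4+2/\ell$ already for $n \geq k[(4k-3)^\ell+1]$. We do not use this below.

\medskip

A {\bf $j$-fan} from a node set $Q$ is a set of $j$ paths that are pairwise disjoint outside $Q$,
where each path starts in $Q$, has at least one edge, and does not return to $Q$.
The last nodes of the paths are the {\bf feet} of the fan.

\begin{lemma} \label{l:fan}
Let $\PP$ be a $j$-fan from $Q$ in a graph $D$, $j \geq 0$.
There are sets $Q=Y_0 \subs Y_1 \subs \cdots$, none of which contains a foot of $\PP$, such that for all $i$:
\begin{itemize}
\item[(i)]
$Y_{i+1}$ contains all but at most $j$ nodes of $N_D(Y_i)$.
\item[(ii)]
For every $z \in Y_i \sem Q$ there is a $(j+1)$-fan from $Q$ that has at most $i$ edges outside $\PP$, and whose feet are $z$ and the feet of $\PP$.
\end{itemize}
The sets and the fans can be computed in polynomial time.
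\end{lemma}
\begin{proof}
Use the usual flow network. Contract $Q$ into a source, and replace every other node $v$ by an arc $v^-v^+$ of capacity $1$.
Replace every edge $uv$ by arcs $u^+v^-$ and $v^+u^-$ of infinite capacity.
The fan $\PP$ defines a flow that ends at the nodes $z^+$ of its feet.
For $i \geq 1$ let $Y_i$ consist of $Q$ and those $z$ for which the residual network has a path from the source to $z^+$
that uses at most $i$ edges outside $\PP$.
If $z$ is a foot, then no residual arc enters $z^+$.
Augmenting along the path to $z^+$ gives (ii).

For (i) let $v \in N_D(Y_i)$. Then $v^-$ is reachable using at most $i+1$ edges outside $\PP$.
If $v$ is not on $\PP$, then $v \in Y_{i+1}$.
If $v$ is on a path of $\PP$, we can walk back along this path, so all nodes that precede $v$ on it are in $Y_{i+1}$.
Thus each path of $\PP$ has at most one node of $N_D(Y_i) \sem Y_{i+1}$.
\qed
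\end{proof}

\section{Finding a small piece or a small anchor} \label{s:pieces}

Let
$$
\theta=\frac{1}{24q} \ , \qquad b=\frac{4k}{\theta}=O(k^5) \ ,
$$
and assume $n \geq b+k$.
In this section $L$ is a graph on $V$, and $w \geq 0$ are node weights that satisfy
\begin{equation} \label{e:w}
\begin{array}{l}
w(V) \leq \theta n \ , \mbox{ and} \\[2pt]
w(Y) \geq 1 \ \mbox{ whenever } Y \neq \emptyset, \ |N_L(Y)|<k \mbox{ and } Y \cup N_L(Y) \neq V \ .
\end{array}
\end{equation}
In the applications $L$ consists of cheap edges, and $w(v)$ measures the expensive edges at $v$.
Let $H(s)$ be the $s$-th harmonic number, and for $1 \leq s \leq n$ let
$$
\varphi(s)=4k+\theta s\left(2-\frac{H(s)}{H(n)}\right) \ .
$$
This function is non-decreasing, since $sH(s)-(s-1)H(s-1)=H(s-1)+1 \leq 2H(n)$.

\begin{definition}
A {\bf piece} is a biset $\A$ covered by no edge of $L$ such that $|A^+| \geq q$ and $|\p\A|+w(A) \leq \varphi(|A^+|)$.
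It is {\bf small} if $|A^+| \leq b$, and {\bf large} otherwise.
\end{definition}

By (\ref{e:w}), $(V,V)$ is a piece. Since $\varphi(s) \leq 4k+2\theta s$, we have
\begin{equation} \label{e:size}
|\p\A|+w(A) \leq \left\{\begin{array}{ll} 12k & \mbox{if } \A \mbox{ is a small piece,} \\ 3\theta|A^+| \ \ & \mbox{if } \A \mbox{ is a large piece.} \end{array}\right.
\end{equation}

Fix a large piece $\A$. Let $m=|A^+|$, and let $D$ be the subgraph of $L$ induced by $A^+$.
Call a separation $(Y,X,Y')$ of $D$ {\bf splitting} if $|Y|,|Y'| \geq q$ and
\begin{equation} \label{e:split}
|X| \leq 2k+\frac{\theta |Y|}{2} \cdot \frac{H(m)-H(|Y|)}{H(n)} \ .
\end{equation}

\begin{lemma} \label{l:split}
If $(Y,X,Y')$ is splitting, then $(A \cap Y,Y \cup X)$ or $(A \cap Y',Y' \cup X)$ is a piece.
Its outer part has fewer than $m$ nodes.
\end{lemma}
\begin{proof}
No edge of $L$ covers either biset, and both outer parts have between $q$ and $m-1$ nodes.
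Their boundary sizes and inner weights sum to at most $|\p\A|+w(A)+2|X| \leq \varphi(m)+2|X|$.
On the other hand, with $y=|Y|$,
\begin{eqnarray*}
\varphi(|Y \cup X|)+\varphi(|Y' \cup X|) & \geq & \varphi(y)+\varphi(m-y) \\
& \geq & \varphi(m)+4k+\theta y\,\frac{H(m)-H(y)}{H(n)} \ \geq \ \varphi(m)+2|X| \ .
\end{eqnarray*}
So one of the two bisets satisfies the inequality that defines a piece.
\qed
\end{proof}

Call a set $Y \subs A^+$ {\bf deficient} if $0<|Y|<q$ and $|N_D(Y)|<k$.
A node of $A^+$ is {\bf good} if it belongs to no deficient set.

\begin{lemma} \label{l:good}
At least $m/2$ nodes are good.
\end{lemma}
\begin{proof}
Consider the bisets on $A^+$ that are covered by no edge of $D$, have between $1$ and $q-1$ inner nodes, and have fewer than $k$ boundary nodes.
Their inner parts are exactly the deficient sets. By (\ref{e:posi}) they form a weakly posi-uncrossable family.

A deficient set $Y \subs A$ has $N_L(Y)=N_D(Y)$, so $w(Y) \geq 1$ by (\ref{e:w}).
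Every other deficient set meets $\p\A$.
By (\ref{e:size}), at most $|\p\A|+w(A) \leq 3\theta m$ deficient sets are pairwise disjoint.
Lemma~\ref{l:union} with $p=2q$ bounds their union by $12q\theta m=m/2$.
\qed
\end{proof}

\begin{lemma} \label{l:paths}
Given two nonadjacent nodes $u,v$ of $D$, one can find in polynomial time one of the following:
a splitting separation, a deficient set that contains $u$ or $v$,
or $k$ internally disjoint $uv$-paths in $D$ with $O(k^5\log^2 n)$ edges in total.
\end{lemma}
\begin{proof}
Let $\lambda=\theta/(8H(n))$ and $\ell=3\lceil (\ln n)/\lambda \rceil=O(k^4\log^2 n)$.
Suppose that we already have $j<k$ paths. Deleting $v$ turns them into a $j$-fan from $\{u\}$ in $D-v$.
Apply Lemma~\ref{l:fan} to this fan.
If $Y_\ell$ contains a neighbor of $v$, we get $j+1$ paths with at most $\ell+1$ additional edges.

Otherwise, for $i \leq \ell$ let $X_i=N_D(Y_i)$ and $Y'_i=A^+ \sem (Y_i \cup X_i)$.
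Then $(Y_i,X_i,Y'_i)$ is a separation of $D$ with $u \in Y_i$ and $v \in Y'_i$.
We show that for some $i$ one of its sides is deficient, or it is splitting in one of the two orders of its sides.

Suppose not. Let $g_i=|Y_{i+1}|-|Y_i|$ and $s_i=\min\{|Y_i|,m-|Y_i|\}$.
By Lemma~\ref{l:fan}(i), $g_i \geq |X_i|-k+1$. We claim that $g_i \geq \lambda s_i$.
\begin{itemize}
\item
We always have $|X_i| \geq k$. If a side has fewer than $q$ nodes, this is because it is not deficient.
Otherwise it is because (\ref{e:split}) fails.
So $g_i \geq 1$, which proves the claim when $s_i<2q$.
\item
If $s_i \geq 2q$ and $|X_i| \geq s_i/2$, then $g_i \geq s_i/2-k \geq s_i/4$.
\item
If $s_i \geq 2q$ and $|X_i|<s_i/2$, then both sides have at least $s_i/2 \geq q$ nodes.
The smaller side has $y \leq m/2$ nodes, so $H(m)-H(y) \geq 1/2$.
As (\ref{e:split}) fails for it, $|X_i|>2k+\theta y/(4H(n)) \geq 2k+\lambda s_i$.
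\end{itemize}
Thus $|Y_i|$ grows by a factor of at least $1+\lambda$ per step until it exceeds $m/2$.
After that $m-|Y_i|$ is multiplied by at most $1-\lambda$ per step.
This gives $Y_\ell=A^+$, which contradicts $v \notin Y_\ell$.
\qed
\end{proof}

\begin{corollary} \label{c:dich}
One can find in polynomial time a small piece, or an anchor in $L$ with $O(k^7\log^2 n)$ edges.
\end{corollary}
\begin{proof}
Start with the piece $(V,V)$. While the current piece is large, apply Lemma~\ref{l:paths} to all nonadjacent pairs.
If some pair yields a splitting separation, pass to a smaller piece by Lemma~\ref{l:split}.
Otherwise discard the nodes of the deficient sets that were found.
By Lemma~\ref{l:good} at least $m/2 \geq k$ nodes remain. Take any $k$ of them.
The edges between them and the paths found for their nonadjacent pairs form the anchor.
\qed
\end{proof}

\section{Ratio $2+\epsilon$ relative to the LP (Theorem~\ref{t:eps})} \label{s:eps}

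Let $x$ be an optimal Biset-LP solution. If $\tau=0$ we return its support, so assume $\tau>0$. Let
$$
\xi=\frac{\epsilon}{8} \ , \qquad \Lambda=\frac{12k}{\xi} \ , \qquad
c^*=\frac{2\Lambda\tau}{\theta n}=O\left(\frac{k^5\tau}{\epsilon n}\right) \ .
$$
Call an edge {\bf heavy} if its cost exceeds $c^*$, and let $L$ consist of all the other edges of $\hat G$.
Let $w(v)$ be $\Lambda$ times the total $x$-value of the heavy edges at $v$.

The heavy edges have total $x$-value at most $\tau/c^*$, so $w(V) \leq \theta n$.
If $Y$ is as in (\ref{e:w}), then only heavy edges cover the proper biset $(Y,Y \cup N_L(Y))$.
Their $x$-value is at least $1$, so $w(Y) \geq 1$.
Also $n \geq b+k$ if $C$ is large enough. We can thus apply Corollary~\ref{c:dich}.

If it returns an anchor, then Lemma~\ref{l:anchor} gives a solution of cost at most $2\tau+O(k^7\log^2 n) \cdot c^*$.

Suppose that it returns a small piece $\A$. Obtain $G$ from $\hat G$ by deleting the heavy edges that have an end in $A$.
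No edge of $G$ covers $\A$. By (\ref{e:size}) the deleted edges have total $x$-value at most $12k/\Lambda=\xi$.

We claim that $x'_e=\min\{1,x_e/(1-\xi)\}$ is a feasible Biset-LP solution in $G$.
Consider a proper biset $\B$ with $f=k-|\p\B|$, and let $j$ be the number of edges of $G$ that cover $\B$ and have $x'_e=1$.
If $j \geq f$ we are done.
Otherwise the other edges of $G$ that cover $\B$ have $x$-value at least $f-j-\xi \geq (1-\xi)(f-j)$,
and so they have $x'$-value at least $f-j$. This proves the claim. In particular, $G$ is $k$-connected.

Let $F$ be the set of edges of $G$ with an end in $A$. None of them is heavy.
For each $r \in A$ use Lemma~\ref{l:root} in $G$ to compute a subgraph $J$ of cost at most $2\tau/(1-\xi)$.
By Lemma~\ref{l:irrelevant}, $J \cup F$ is $k$-connected for some $r$.
For this $r$, take an inclusion minimal $F' \subs F$ such that $J \cup F'$ is $k$-connected.

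A theorem of Mader \cite{M1} states that in a $k$-connected graph, a cycle none of whose edges can be deleted
without losing $k$-connectivity contains a node of degree $k$.
So every nonempty subgraph of $(A^+,F')$ has a node of degree at most $k$, and $|F'| \leq kb=O(k^6)$.

In both cases the cost is at most
$$
\frac{2\tau}{1-\xi}+O(k^7\log^2 n) \cdot c^* \leq \left(2+\frac{\epsilon}{2}+O\left(\frac{k^{12}\log^2 n}{\epsilon n}\right)\right)\tau \ .
$$
This is at most $(2+\epsilon)\tau$ if $C$ is large enough, and Theorem~\ref{t:eps} follows.

\medskip

To see that the constant $2$ is tight for the LP, take a cycle of unit cost edges on $n'=n-k+1 \geq 3$ nodes.
Add $k-1$ nodes, each joined to all other nodes at cost $0$. Then $\opt \geq n'-1$.
Let $x$ be $1/2$ on the cycle and $1$ elsewhere, and let $\A$ be proper.
If $A$ or $A^*$ has no cycle node, then $x(\delta(\A))=|A||A^*| \geq n-|\p\A|-1 \geq k-|\p\A|$.
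Otherwise each added node contributes at least $1$ to $|\p\A|+x(\delta(\A))$, and so does the cycle.
Thus $\tau \leq n'/2$, and the gap is at least $2-2/n'$.

\section{Ratio $2$ for fixed $k$ (Theorem~\ref{t:two})} \label{s:two}

In this section $k$ is fixed, and all constants may depend on $k$. Let $K=2k-1$.

An edge of an optimal solution that we guess correctly is paid for once rather than twice. This saving will pay for an anchor.
In a sparse graph we can afford to guess $O(\log n)$ edges, so we first improve the anchor of Corollary~\ref{c:dich} to this size.
In a dense graph guessing is more expensive, but we show that the anchor is then proportionally smaller.
Both anchors come from many fans that share their feet.

\begin{lemma} \label{l:count}
Let $Q \neq \emptyset$ be a node set in a graph $D$ on $m$ nodes, let $\lambda>0$, and let $M \geq 2(|Q|+K)$.
Suppose that $|N_D(Y)| \geq K+\lambda|Y|$ for all $Y \supseteq Q$ with $|Y \cup N_D(Y)| \leq M$.
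Then at least $(M/2)^K$ sequences of $K$ nodes are the feet of a $K$-fan from $Q$ with at most $K(1+\ln m/\ln(1+\lambda))$ edges.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{l:fan} to a $j$-fan with $j<K$.
As long as $|Y_i \cup N_D(Y_i)| \leq M$, we have $|Y_{i+1}|>(1+\lambda)|Y_i|$.
So $|Y_i \cup N_D(Y_i)|>M$ for some $i \leq \ln m/\ln(1+\lambda)$, and then $|Y_{i+1} \sem Q| \geq M-K-|Q| \geq M/2$.
Thus there are at least $M/2$ choices for the next foot, each at the price of at most $i+1$ new edges.
Repeat this $K$ times, starting with the empty fan.
\qed
\end{proof}

\begin{lemma} \label{l:sparse}
If $L$ and $w$ are as in Section~\ref{s:pieces}, then there is a small piece, or $L$ contains an anchor with $O(\log n)$ edges.
\end{lemma}
\begin{proof}
Take a piece $\A$ with $m=|A^+|$ minimum. Suppose that it is large, and let $D$ be as in Section~\ref{s:pieces}.
By Lemma~\ref{l:split}, $D$ has no splitting separation.
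By Lemmas~\ref{l:good} and~\ref{l:paths}, the edge set of $D$ is an anchor for any $k$ good nodes.
So we may assume that $m$ exceeds any constant that we need. Let
$$
h=q^k \ , \qquad p={h \choose q} \ , \qquad \eta=\frac{1}{2Kp} \ , \qquad M=m^{1-\eta} \ .
$$

{\em Fans from sets of size $q$.}
Let $|Y| \geq q$ and $|Y \cup N_D(Y)| \leq M$. Then $Y$ and $N_D(Y)$ define a separation whose sides both have at least $q$ nodes.
Also $H(m)-H(|Y|) \geq \eta\ln m-1 \geq (\eta/2)\ln m$.
Since (\ref{e:split}) fails, $|N_D(Y)|>2k+\lambda|Y|$ for $\lambda=\theta\eta\ln m/(4H(n))$.
Here $\lambda \leq 1$, so $\ln m/\ln(1+\lambda)=O(\log n)$.
Call a $K$-fan {\bf short} if it satisfies the resulting $O(\log n)$ bound of Lemma~\ref{l:count}.
Then for every set $Q$ of $q$ nodes, at least $(M/2)^K$ sequences are the feet of a short $K$-fan from $Q$.

{\em Neighborhoods of good nodes.}
Let $u$ be good. We claim that there is a set $W_u \ni u$ of $h$ nodes with the following property.
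For every $X$ with $|X|<k$ and $u \notin X$, some set of $q$ nodes in $W_u \sem X$ contains $u$ and is connected in $D$.

Since $u$ is good, for each such $X$ the component of $u$ in $D-X$ contains a connected set $Q(X) \ni u$ of size $q$.
Let ${\cal X}$ be the smallest family that contains $\emptyset$, and contains $X \cup \{v\}$
whenever $X \in {\cal X}$, $|X|<k-1$ and $v \in Q(X) \sem \{u\}$.
Then $|{\cal X}| \leq q^{k-1}$. Let $W_u$ be any set of $h$ nodes that contains $Q(X)$ for all $X \in {\cal X}$.
Given $X$, take a maximal $X_0 \in {\cal X}$ with $X_0 \subs X$. By maximality $Q(X_0)$ avoids $X$, which proves the claim.

{\em Common feet.}
List $W_u$ as $u_1=u,u_2,\ldots,u_h$. For each of the $p$ index sets $I$ of size $q$ let $Q_u(I)=\{u_i:i \in I\}$.
A {\bf profile} assigns to each $I$ a sequence $Z_I$ of $K$ nodes.
We say that $u$ {\bf admits} the profile if for every $I$ there is a short $K$-fan from $Q_u(I)$ with feet $Z_I$.

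There are $m^{Kp}$ profiles, and each good node admits at least $(M/2)^{Kp}=m^{Kp-1/2}/2^{Kp}$ of them.
By Lemma~\ref{l:good}, one profile is admitted by at least $\sqrt{m}/2^{Kp+1}$ good nodes.
At most $h$ of these nodes have the same set $W_u$.
The sunflower lemma \cite{ER} says that a large enough family of sets of size $h$ contains
any prescribed number of sets whose pairwise intersections are all equal.
Applying it, and then the pigeonhole principle, we get a set $R$ of $k$ of these nodes and a set $W_0$
such that for all distinct $u,v \in R$:
\begin{itemize}
\item
$W_u \cap W_v=W_0$, and each node of $W_0$ has the same index in both lists.
\item
The map $u_i \mapsto v_i$ is an isomorphism between the subgraphs of $D$ induced by $W_u$ and $W_v$.
\end{itemize}
Let $F$ consist, for each $u \in R$, of the edges of $D$ inside $W_u$ and the $p$ short fans of $u$ for this profile.
Then $|F|=O(\log n)$.

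We show that $F$ is an anchor for $R$. Let $|X|<k$.
The $k$ sets $W_v \sem W_0$ with $v \in R$ are pairwise disjoint, so $X \cap W_v \subs W_0$ for some $v \in R$.
Let $u \in R \sem X$, and let $Q_u(I) \ni u$ be a connected set that avoids $X$.
Then $Q_v(I)$ is connected and contains $v$. It also avoids $X$, since $v_i \in X$ implies $v_i \in W_0$ and so $v_i=u_i$.
The fans from $Q_u(I)$ and $Q_v(I)$ have the same $K=2k-1$ feet, and $X$ meets at most $k-1$ paths of each.
So some foot is reached by both fans in $(V,F)-X$.
Thus every $u \in R \sem X$ lies in the component of $v$.
\qed
\end{proof}

The next lemma interpolates, for anchors, between two known results on small subdivisions of cliques.
These are the results of Montgomery \cite{Mo} for constant $\Delta$, and of Kostochka and Pyber \cite{KP} for $\Delta=n^{\Omega(1)}$.
The choice of the subgraph in the proof follows Mader \cite{M2}.

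\begin{lemma} \label{l:dense}
There is a constant $\Delta_0$ such that every graph with $n$ nodes and $\Delta n$ edges, $\Delta \geq \Delta_0$,
contains an anchor with $O(\log n/\log\Delta)$ edges.
\end{lemma}
\begin{proof}
Let $a=4^Kk^2$, $\Delta_0=a^2$, $\gamma=\ln\Delta/(2\ln n)$, and $\psi(s)=a(s-K)s^\gamma$.
Since $n^\gamma=\sqrt{\Delta} \geq a$, the graph has at least $\psi(n)$ edges.
Take an induced subgraph $D$ with the least number $m \geq 2K$ of nodes that has at least $\psi(m)$ edges.
From $m^2/2 \geq \psi(m) \geq am/2$ we get $m \geq a>2K$.
By minimality, every degree in $D$ exceeds $\psi(m)-\psi(m-1) \geq a$.

Let $\eta=1/(2K)$ and $M=m^{1-\eta}$. Let $Y \neq \emptyset$ have $y=|Y|$ and $y^+=|Y \cup N_D(Y)| \leq M$.
Every edge of $D$ lies inside $Y \cup N_D(Y)$ or inside the complement of $Y$.
Both sets have fewer than $m$ nodes, and by the degree bound both have at least $2K$ nodes. Hence
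$$
a(m-K)m^\gamma<\psi(y^+)+\psi(m-y) \leq a(y^+-K)(y^+)^\gamma+a(m-y-K)m^\gamma \ .
$$
This gives $y^+-K>y(m/y^+)^\gamma \geq ym^{\eta\gamma}$.
So Lemma~\ref{l:count} applies to every single node, with $1+\lambda=m^{\eta\gamma}$.
The resulting fans have at most $K(1+1/(\eta\gamma))=O(\log n/\log\Delta)$ edges.

Each of the $m$ nodes has such fans to at least $m^{K-1/2}/2^K$ of the $m^K$ sequences.
So one sequence is shared by at least $\sqrt{m}/2^K \geq k$ nodes.
The fans of $k$ of these nodes form an anchor, because fewer than $k$ deleted nodes destroy at most $2k-2<K$ paths in any two of the fans.
\qed
\end{proof}

We can now give the algorithm. Instances with $n$ below a suitable constant are solved by exhaustive search.
The constant $\kappa$ is determined in the analysis.

\medskip

\begin{algorithm}[H]
\caption{{\sc Root-or-Anchor}$(\hat G,c)$}
\ForEach{$A \subs V$ with $|A| \leq b$, $r \in A$, and set $F$ of at most $b^2$ edges with an end in $A$}
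{
in a copy of $\hat G$, set the costs in $F$ to $0$ and delete the other edges with an end in $A$ \\
if the copy is $k$-connected, compute $J$ from an optimal LP solution by Lemma~\ref{l:root}, and record $J \cup F$ if it is $k$-connected
}
compute an anchor $F_0$ whose cost is within a factor $k^2$ of the minimum \\
sort $\hat E$ by cost \\
\ForEach{interval $I$ in this order and $S \subs I$ with ${|I| \choose |S|} \leq n^\kappa$}
{
apply Lemma~\ref{l:anchor} to $F_0$ with the costs in $S$ set to $0$, and record the result
}
return the recorded solution of least original cost
\end{algorithm}

\medskip

To compute $F_0$, try all sets $R$ of $k$ nodes.
For each pair in $R$ take the cheaper of the edge between them, if there is one, and a min-cost set of $k$ internally disjoint paths.
Each of these costs no more than any anchor for $R$.
The algorithm thus runs in polynomial time.

Let $G$ be an optimal solution; it has at least $n$ edges.
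Call its $N=\lfloor \theta n/(26k) \rfloor$ most expensive edges {\bf heavy}, and let $c^*$ be the least cost of a heavy edge.
Let $L$ consist of the other edges of $G$, and let $w(v)$ be $13k$ times the number of heavy edges at $v$.
Then (\ref{e:w}) holds, since $G$ is $k$-connected. So Lemma~\ref{l:sparse} applies, and there are two cases.

\medskip
\noindent{\em Case 1: There is a small piece $\A$.}
By (\ref{e:size}) we have $w(A) \leq 12k$, so no heavy edge has an end in $A$. Hence no edge of $G$ covers $\A$.
Let $F$ be the set of edges of $G$ with an end in $A$, so $|F| \leq b^2$.
For these $A$ and $F$, the copy built in the first loop contains $G$, and none of its edges covers $\A$.
Its LP value is at most $\opt-c(F)$.
By Lemma~\ref{l:irrelevant}, for some $r \in A$ the graph $J \cup F$ is $k$-connected.
Its cost is at most $c(F)+2(\opt-c(F)) \leq 2\opt$.

\medskip
\noindent{\em Case 2: $L$ contains an anchor with $O(\log n)$ edges.}
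Then $c(F_0)=O(c^*\log n)$.
It suffices to show that the second loop tries a set $S$ of edges of $G$ with $c(S) \geq c(F_0)$.
Indeed, the solution recorded for such $S$ costs at most
$$
c(F_0)+c(S)+2(\opt-c(S)) \leq 2\opt \ .
$$
If $c(F_0)=0$ we take $S=\emptyset$, so assume $c(F_0)>0$. Then $c^*>0$.

For $j \geq 0$ let $E_j$ be the set of edges of $\hat G$ with cost in $[2^jc^*,2^{j+1}c^*)$, and let $N_j$ be the number of them that are in $G$.
Since $\sum_j N_j \geq N$, we can fix $j$ with $N_j \geq N/2^{j+1}$.
Let $s=\lceil c(F_0)/(2^jc^*) \rceil$. Any $s$ edges of $G$ in $E_j$ can serve as $S$.
All single edges are tried, so assume $s \geq 2$. Then $s \leq 2c(F_0)/(2^jc^*)$, and thus
\begin{equation} \label{e:s1}
s \cdot 2^j=O(\log n) \ .
\end{equation}
In particular $N_j=\Omega(n/\log n)$, so $N_j \geq s$ for large $n$.

Let $\Delta=\max\{2,|E_j|/n\}$. We claim that
\begin{equation} \label{e:s2}
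s \cdot \log\Delta=O(\log n) \ .
\end{equation}
If $\Delta<\Delta_0$, this follows from (\ref{e:s1}).
Otherwise Lemma~\ref{l:dense} gives an anchor inside $E_j$, so $c(F_0)=O(2^jc^*\log n/\log\Delta)$, and (\ref{e:s2}) follows again.

The set $E_j$ is an interval in the sorted order. Divide it into $\lfloor N_j/s \rfloor$ intervals of nearly equal length.
One of them, $I$, contains at least $s$ edges of $G$, and $|I| \leq 3s|E_j|/N_j=O(s\Delta 2^j)$.
By (\ref{e:s1}) and (\ref{e:s2}),
$$
{|I| \choose s} \leq \left(\frac{e|I|}{s}\right)^s=2^{O(s(\log\Delta+j+1))} \leq n^\kappa
$$
for a suitable constant $\kappa$. So all subsets of $I$ of size $s$ are tried, and one of them is the required set $S$.

In both cases the algorithm records a solution of cost at most $2\opt$, and Theorem~\ref{t:two} is proved.

\end{document}
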